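\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[height=22cm, width=16cm, hmarginratio={1:1}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\fc}{\mathfrak c}
\newcommand{\e}{\varepsilon}
\newcommand{\ev}{{\rm ev}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ob}{{\rm ob}}

\begin{document}

\title{The $(2g)!$ law in Gromov--Witten correlators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
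Witten's intersection numbers and GUE correlators obey bounds of order $(2g)!$ in the genus~$g$,
and Shenker predicted this growth for every closed string theory.
We prove the predicted upper bound for the Gromov--Witten invariants of every smooth complex projective variety,
uniformly in the genus, the degree and the descendant insertions.
Hence the genus expansion of the free energy has a Borel transform with positive radius of convergence.
For a Calabi--Yau threefold with nonzero Euler characteristic this radius is almost everywhere finite.
The proof bounds Gromov--Witten invariants by Witten's intersection numbers with additional marked points,
and then counts ribbon graphs.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{section1}
For $2g-2+n>0$, {\it Witten's intersection numbers} are the integrals
\beq\label{witten}
\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\Mb_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}
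\eeq
over the moduli space of stable curves. They are governed by the KdV hierarchy \cite{Wi91,Ko92}.
They are also tied to the enumeration of maps (ribbon graphs) by Kontsevich's identity~\cite{Ko92}
\beq\label{konts}
\sum_{d_1,\dots,d_n\ge0}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod_{a=1}^n\frac{(2d_a-1)!!}{z_a^{2d_a+1}}
=\sum_G\frac{2^{2g-2+n}}{|{\rm Aut}\,G|}\prod_{\text{edges}}\frac1{z'+z''}.
\eeq
Here $G$ runs over trivalent maps of genus~$g$ whose faces are labelled by $z_1,\dots,z_n$,
and $z',z''$ are the labels on the two sides of an edge.
The connected correlators of the Gaussian unitary ensemble (GUE) count maps as well.
Okounkov~\cite{O00} recovered~\eqref{witten} from their large degree limit, and
Yang~\cite{Y26} recently used this limit to derive the KdV equation from the Toda lattice.

The link with maps controls the size of all these numbers. There are at most $C^E(2g)!$ maps of genus~$g$
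with $E\ge1$ edges, for an absolute constant~$C$. So the growth in the degree is at most exponential,
with a bound on the rate that is common to all genera, and the growth in the genus is at most $(2g)!$.
After the work of Gross and Periwal~\cite{GP88}, Shenker~\cite{She91} argued from matrix models that $(2g)!$ is the
growth of every closed string perturbation series. For topological strings on compact Calabi--Yau threefolds
this is a basic hypothesis of the work on resurgence (see e.g.~\cite{CSV16,GKKM23}),
since it is what makes the Borel transform of the genus expansion a function.

To formulate the prediction, let $X\subset\PP^N$ be a connected smooth complex projective variety with hyperplane class~$h$,
and fix a norm on $H^*(X,\CC)$. The {\it Gromov--Witten correlators} of~$X$ are
\beq
\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_{g,\beta}
=\int_{[\Mb_{g,n}(X,\beta)]^\vir}\prod_{a=1}^n\psi_a^{k_a}\,\ev_a^*\gamma_a .
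\eeq
They are zero by convention when $\beta=0$ and $2g-2+n\le0$. We give Shenker's prediction the following precise form.

\smallskip

\noindent{\bf The $(2g)!$ bound.}
{\it There is a constant $C$ such that, for all $g,n,d,k_1,\dots,k_n\ge0$ and all $\gamma_1,\dots,\gamma_n\in H^*(X,\CC)$,}
\beq\label{main}
\sum_{h\cdot\beta=d}\bigl|\langle\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)\rangle_{g,\beta}\bigr|
\;\le\; C^{g+n+d}\,(2g)!\;n!\,\prod_{a=1}^n\frac{\|\gamma_a\|}{k_a!}.
\eeq

\smallskip

Our main result, Theorem~\ref{thm1}, is that this bound holds for every~$X$.
No semisimplicity, torus action or mirror theorem is assumed, and the classes $\gamma_a$ may be odd or transcendental.
The factor $(2g)!$ is optimal up to exponentials already for a point, where $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$.
It follows from~\eqref{main} that the free energies of all genera converge on one domain, and that the Borel transform of the genus expansion
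has positive radius of convergence there (Corollary~\ref{cor1}). For a Calabi--Yau threefold with nonzero Euler characteristic,
such as the quintic, the genus expansion diverges at exactly the predicted rate for almost every large
complexified K\"ahler class (Corollary~\ref{cor2}). We do not address the analytic continuation of the Borel transform.

Most earlier work concerns a fixed genus. There \eqref{main} gives the projective case of a bound conjectured by
Zinger \cite[Conjecture~1]{Zin14}, which implies the convergence expected in~\cite{KM94}.
Zinger proved his bound for projective spaces, and in genus zero for ambient insertions on complete intersections (see~\cite{Zin16}).
Coates and Iritani~\cite{CI15} obtained a domain of convergence common to all genera, assuming semisimplicity and convergence in genus zero.
We refer to \cite{LLYZ26,Mil26,Iri26} for recent convergence theorems for flag varieties and GKM manifolds,
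and to~\cite{GTX26} for fixed genus asymptotics for~$\PP^2$.
For arbitrary~$X$, McLean~\cite{McL26} bounded the primary invariants of genus zero; his bound does not give convergence.

The subject of this paper is the dependence on~$g$. It is understood for a point \cite{Agg21,GYZ26}, and
Borot, Eynard and Giacchetto~\cite{BEG24} proved a factorial upper bound for topological recursion, a method tied to semisimple theories.
We know of no earlier proof of the $(2g)!$ bound even for the quintic.

We prove~\eqref{main} by showing that, up to an exponential factor and the norms $\|\gamma_a\|$, its left-hand side is dominated by integrals of the form
\beq\label{dominate}
\frac1{(\mu-n)!}\int_{\Mb_{g,\mu}}\frac{\psi_1^{\kappa_1}\cdots\psi_n^{\kappa_n}}{(1-\psi_1)\cdots(1-\psi_\mu)},
\qquad \mu=O(g+n+d),\quad \kappa_a=k_a-O(1).
\eeq
These are then estimated by~\eqref{konts}. To reach~\eqref{dominate}, we write a stable map as a tuple of logarithmic
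differentials on a curve with $\mu$ marked points, and use the values of the differentials at the marked points as coordinates.
This describes the cone that defines the virtual class by $O(\mu)$ variables and equations of bounded degree, so that B\'ezout's inequality applies.
The description is needed only at the generic points of the cone, because positivity controls the boundary.
The general plan of estimating a virtual class by comparison with a simpler ambient space appears in~\cite{McL26}.
The positivity comes from \cite{FL83,Ber09,Fin22}.

\smallskip

\noindent{\bf Organization of the paper.} Section~\ref{section2} collects the facts on nef bundles and virtual classes that we need.
Section~\ref{section3} contains the proof of~\eqref{main} and of the two corollaries.

\section{Review of nef bundles and virtual classes}\label{section2}
This section recalls some positivity theorems and adapts them to stable maps.

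\subsection{Nef bundles and degrees}
Let $Y$ be an integral Deligne--Mumford stack of finite type, equipped with finitely many rational maps to proper
Deligne--Mumford stacks. A {\it model} of~$Y$ is a smooth projective variety with a dominant generically finite rational map to~$Y$,
on which all these maps become morphisms. By $\int_Y$ we mean the integral over a model divided by the degree of the model.
It does not depend on the model, and it is zero on classes of the wrong degree.

We write $\PP(V)$ for the bundle of rank one quotients of a vector bundle~$V$. The bundle $V$ is {\it nef} if $\cO_{\PP(V)}(1)$ is nef.
Pullbacks, quotients and extensions of nef bundles are nef. We use the theorem of Fulton and Lazarsfeld
(\cite{FL83}, \cite[Chapter~8]{Laz04}) that {\it any product of Chern classes of nef bundles has nonnegative degree on an irreducible projective variety.}

For divisor classes, $a\le b$ means that $b-a$ is effective. Replacing one factor at a time gives
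\beq\label{compare}
\int_Ya_1\cdots a_\nu\le\int_Yb_1\cdots b_\nu\qquad\text{if all $a_i,b_i$ are nef and $a_i\le b_i$.}
\eeq
MacPherson's graph construction \cite[\S18.1]{Ful98} gives an analogue in higher rank.

\begin{lemma}\label{graph}
Let $\varphi:B\to V$ be a generically injective map of nef bundles on an irreducible projective variety~$Y$.
Suppose that its image lies in a subbundle $I\subset V$ of the same rank as~$B$, as is the case on a suitable model.
Then, for every product $\alpha$ of nef divisor classes,
\[
\int_Yc_i(B)\,\alpha\le\int_Yc_i(V)\,\alpha,\qquad \int_Yc_i(V/I)\,\alpha\le\int_Yc_i(V)\,\alpha .
\]
\end{lemma}
\begin{proof}
The graphs of $t\varphi$, $t\in\CC$, are sections of a Grassmann bundle of $B\oplus V$.
The tautological quotient bundle is nef, and it restricts to $V$ on these sections.
As $t\to\infty$ they tend to an effective cycle. One component of this cycle is the section given by~$I$, on which the
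quotient bundle is $B\oplus V/I$. The other components contribute nonnegatively.
Hence $\int c_i(B\oplus V/I)\alpha\le\int c_i(V)\alpha$, and every term of the Whitney expansion of the left-hand side is nonnegative.
\end{proof}

Now let $S$ be an integral proper Deligne--Mumford stack, $A$ an effective nef Cartier divisor on~$S$, and $\Psi$ a product of nef divisor classes.
Let $S^\circ\subset S\setminus A$ be a dense open substack which is a variety.
For an irreducible locally closed subvariety $Y\subset S^\circ\times\Af^K$ define
\beq\label{defdeg}
\deg Y=\sum_{a,b\ge0}\int_Y\Psi A^aH^b,
\eeq
where $H$ is the hyperplane at infinity in $\PP^K$.

\begin{lemma}\label{bezout}
{\rm(i)} Let $B$ be a nef bundle on~$S$, and let $B\to\cO(A)^{\oplus K}$ be injective on the fibres over~$S^\circ$, with image
$Y\subset S^\circ\times\Af^K$. Then $\deg Y\le2^{K+1}\sum_a\int_S\Psi A^a$.

{\rm(ii)} Let $Y\subset S^\circ\times\Af^K$ be irreducible of dimension~$\nu$, and let $Y_0\subset Y$ be the zero scheme of a polynomial map
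$\Phi:\Af^K\to\Af^{K'}$ of degree at most~$\delta$, where $\delta\ge1$. Then the degrees of the irreducible components of $Y_0$ have sum at most $\delta^\nu\deg Y$.

{\rm(iii)} The same bound holds for the components of the normal cone $C_{Y_0}Y\subset S^\circ\times\Af^{K+K'}$, counted with multiplicities.
\end{lemma}
\begin{proof}
(i) Add the summand $\cO\to\cO(A)$. On a model of~$S$, let $I\subset\cO(A)^{\oplus(K+1)}$ be as in Lemma~\ref{graph},
and put $J=\cO^{\oplus(K+1)}/I(-A)$. The closure of $Y$ is the bundle of lines in $I(-A)$, so the powers of $H$ push forward to the classes $c_i(J)$.
The bundle $J$ is nef, and $c_i(J(A))-c_i(J)$ is a nonnegative combination of the classes $c_{i-j}(J)A^j$.
Lemma~\ref{graph} bounds $c_i(J(A))$ by $\binom{K+1}iA^i$. Summing over~$i$ gives the claim.

(ii) Impose the equations one at a time. If an equation does not vanish on an irreducible variety~$Y'$, it defines an effective divisor
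of class $\delta H$ on the closure of~$Y'$. The new components therefore have total degree at most $\delta\deg Y'$.
So the sum of $\delta^{\dim Y'}\deg Y'$ over all components never increases.

(iii) On a model of the graph of~$\Phi$, the hyperplane class of $\PP^{K+K'}$ is at most $\delta H$.
By~\eqref{compare} the graph has degree at most $\delta^\nu\deg Y$.
The closures of the graphs of $t\Phi$, $t\ne0$, all have this same degree, and so does their limit as $t\to\infty$.
The limit is the closure of the cycle $[C_{Y_0}Y]$ plus an effective cycle \cite[Remark~5.1.1]{Ful98}.
\end{proof}

\subsection{The virtual class}
Fix $l\ge3$ and sections $\theta_1,\dots,\theta_r$ generating $T_X(l)$. Assume $n\ge1$, and let $M$ be the union of the stacks $\Mb_{g,n}(X,\beta)$ with $h\cdot\beta=d$.
We write a stable map as $f:(\Sigma,p_1,\dots,p_n)\to X$, and we denote by $\pi$ the projection of the universal curve and by $\omega$ its dualizing sheaf. Put
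\beq
L=f^*\cO(1),\qquad \Lambda=\omega(p_1+\dots+p_n)\otimes L^l,\qquad D=\deg\Lambda=2g-2+n+ld .
\eeq
For an irreducible component $\Gamma\subset\Sigma$ let $D_\Gamma=\deg\Lambda|_\Gamma$. Stability gives
\beq\label{DG}
D_\Gamma\ge\max\{1,\ \deg L|_\Gamma,\ \deg\omega|_\Gamma\}.
\eeq

The line bundle $\Lambda$ is nef on the universal curve, also when there are no marked points, because the direct images of high powers of
$\omega(\sum p_a)\otimes L^3$ are nef \cite[\S4.3]{FuP97}. Consequently the classes
\[
h_a=\ev_a^*h,\qquad \tilde\psi_a=\psi_a+lh_a
\]
are nef on~$M$. Indeed, $\tilde\psi_a$ is $c_1(\Lambda)$ for the family that forgets~$p_a$. The exceptions $d=0$, $(g,n)=(0,3),(1,1)$ are immediate.

Since $H^0(\Sigma,L^{-l}(-\sum p_a))=0$, the sheaves
\beq
B=\pi_*\Lambda,\qquad E=R^1\pi_*\bigl(L^{-l}(-\textstyle\sum p_a)\bigr)^{\oplus r}=(B^\vee)^{\oplus r}
\eeq
are vector bundles. The sections $\theta_i$ induce a morphism $E[-1]\to R\pi_*f^*T_X$ that is surjective on~$H^1$.
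This gives a resolution of $R\pi_*f^*T_X$ by two vector bundles, the second of which is~$E$.

Let $\fc\subset h^1/h^0(R\pi_*f^*T_X)$ be the intrinsic normal cone of $M$ relative to the stack $\mathfrak M_{g,n}$ of prestable curves,
and let $\cC\subset E$ be its preimage. By definition \cite{BF97,Beh97}, $[M]^\vir$ is the intersection of $[\cC]$ with the zero section of~$E$.
Write $[\cC]=\sum_Wm_W[W]$. Each $W$ is the full preimage of a component $\fc_W$ of~$\fc$, of the same multiplicity~$m_W$.
Compactify $E$ to $\PP(B^{\oplus r}\oplus\cO)$ and let $\xi=c_1(\cO(1))$.
By \cite[Proposition~3.3]{Ful98}, for any cohomology class $\gamma$ on~$M$,
\beq\label{virt}
\int_{[M]^\vir}\gamma=\sum_Wm_W\sum_i(-1)^i\int_Wc_i(B^{\oplus r})\,\xi^{{\rm rk}E-i}\,\gamma .
\eeq

A form is {\it strongly positive} if at each point it is a sum of products of forms $\sqrt{-1}\,\sigma\wedge\bar\sigma$, with $\sigma$ of type $(1,0)$.
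Part~(ii) of the next lemma is what allows transcendental insertions.

\begin{lemma}\label{positive}
{\rm(i)} The bundle $B$ is nef. Hence so is~$\xi$.

{\rm(ii)} If $Y$ is a smooth projective variety mapping to~$M$, and $\Theta$ is a smooth closed strongly positive form on~$Y$, then $\int_Yc_i(B^{\oplus r})\,\Theta\ge0$.
\end{lemma}
\begin{proof}
We begin with (ii). After passing to a model, the family of curves over $Y$ is glued along sections from families $\pi_\Gamma$ of connected nodal curves
that are smooth outside a divisor $\{t=0\}$. Here $t$ is a section of a hermitian line bundle, scaled so that $|t|$ is small.
Put $B_\Gamma=\pi_{\Gamma*}(\omega_{\pi_\Gamma}\otimes L^l)$. Taking residues at the marked points and at the gluing sections gives an exact sequence
\[
0\to\bigoplus_\Gamma B_\Gamma\to B\to\bigoplus_pL^l|_p\to\bigoplus_{\Gamma\text{ contracted}}L^l|_\Gamma\to0 .
\]
On each connected union of contracted components the last map has constant coefficients, so its kernel is a direct sum of line bundles $L^l|_p$.
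We may therefore replace $B$ by the direct sum $B'$ of these line bundles and the~$B_\Gamma$.

Give $L$ the Fubini--Study metric, and give $B_\Gamma$ the $L^2$ metric over $\{t\ne0\}$.
Berndtsson \cite[Theorem~1.2]{Ber09} proved that, for a smooth proper family with K\"ahler total space,
the direct image of the relative canonical bundle twisted by a semipositive line bundle is Nakano semipositive.
So $B'$ is Nakano semipositive. The Chern forms of a Nakano semipositive bundle are positive~\cite{Fin22}, hence their products with $\Theta$ are nonnegative.
It remains to show that integration over $\{t\ne0\}$ computes the cohomological pairing.

Near $t=0$ the $L^2$ metric lies between $c$ and $c^{-1}\log(1/|t|)$ times a smooth metric, for some $c>0$.
The upper bound comes from integrating $|dz/z|^2$ over the necks.
Chern forms are polynomials in Segre forms, and Segre forms are fibre integrals of powers of the curvature of $\cO(1)$ on $\PP(B'^{\oplus r})$ \cite{Div16}.
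Working on a fibre power of this projective bundle, it is thus enough to prove that
\beq\label{mass}
\int_{t\ne0}\bigwedge_{a=1}^k(\eta_a+dd^c\varphi_a)\wedge\Theta=\int\bigwedge_{a=1}^k\eta_a\wedge\Theta ,
\eeq
where the $\eta_a$ are smooth and closed, $\eta_a+dd^c\varphi_a\ge0$, and
\[
-\log\log(1/|t|)-O(1)\le\varphi_a\le O(1).
\]
Replace each $\varphi_a$ by the bounded quasi-plurisubharmonic function $\max(\varphi_a,-j)$.
The integrand becomes a signed measure on the whole space, whose integral is the right-hand side of~\eqref{mass}.
By the Chern--Levine--Nirenberg inequalities \cite[Chapter~III, \S3]{Dem}, the integral of $\log(1/|t|)$ against its total variation is $O(j^k)$.
The truncation changes nothing where $\log(1/|t|)<c'\exp(j)$, for a suitable $c'>0$, and the remaining set has mass $O(j^k\exp(-j))$.
Letting $j\to\infty$ gives~\eqref{mass}, and so~(ii).

For (i), take $Y$ to be a curve. Formula~\eqref{mass} with $k=1$ shows that every quotient line bundle of $B'$ has nonnegative degree.
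\end{proof}

\section{A proof of the $(2g)!$ bound}\label{section3}
In this section we establish~\eqref{main} and draw its consequences.

We keep the notation of Section~\ref{section2}. Constants in $O(\cdot)$ depend only on $X\subset\PP^N$ and on the data fixed with it.
We write $a\lesssim b$ if $a\le\exp(O(D))\,b$. Note that $g,n,d=O(D)$ and $D=O(g+n+d)$.
The virtual dimension of every $\Mb_{g,n}(X,\beta)\subset M$ is $O(D)$, so we fix exponents $k_1,\dots,k_n$ with $\sum k_a=O(D)$.

The first lemma is the source of the factor $(2g)!$.

\begin{lemma}\label{maps}
For $2g-2+\mu>0$ and $\mu\ge1$,
\[
\sum_{d_1,\dots,d_\mu\ge0}\langle\tau_{d_1}\cdots\tau_{d_\mu}\rangle_g\prod_{j=1}^\mu d_j!\le81^{6g-6+3\mu}\,4^g\,(2g)!\,\mu! .
\]
\end{lemma}
\begin{proof}
Put all $z_a=1$ in~\eqref{konts}. Since $d_j!\le(2d_j-1)!!$, the left-hand side is at most $\mu!$ times the number of
trivalent maps of genus $g$ with $\mu$ unlabelled faces. Such a map has $b=6g-6+3\mu$ edges.

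Deleting the edges dual to a spanning tree of the dual graph leaves a map with one face.
Walk around a spanning tree of this one-face map. Record whether each step is the first side of a tree edge, the second side of a tree edge,
or a half of one of the $2g$ other edges. The resulting word, together with a matching of the $4g$ halves, determines the one-face map.
The deleted edges are disjoint chords of its face, so they are determined by a second word in three letters.
Both words have a prescribed length at most~$2b$, and the number of matchings is $(4g-1)!!\le4^g(2g)!$.
\end{proof}

We next remove all signs from the problem. Call a class {\it admissible} if it has the form
\beq\label{admissible}
\alpha=c_i(B^{\oplus r})\,\xi^{{\rm rk}E-i}\prod_{a=1}^n\tilde\psi_a^{k_a}h_a^{b_a},\qquad 0\le b_a\le\dim X .
\eeq

\begin{lemma}\label{signs}
We have
\[
\sum_{h\cdot\beta=d}\ \biggl|\int_{[\Mb_{g,n}(X,\beta)]^\vir}\prod_a\tilde\psi_a^{k_a}\ev_a^*\gamma_a\biggr|
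\lesssim\prod_a\|\gamma_a\|\cdot\max_{\alpha\ \rm admissible}\sum_Wm_W\int_W\alpha .
\]
\end{lemma}
\begin{proof}
We may take the $\gamma_a$ from a fixed basis represented by closed forms of pure Hodge type.
Their product $\gamma$ on $X^n$ contributes only if it has some type $(p,p)$.
Give $X^n$ the product of the Fubini--Study metrics, and let $\Omega_p$ be the $p$th power of its K\"ahler form divided by~$p!$.

In a unitary coframe, $\gamma$ is a combination of monomials $dz_I\wedge d\bar z_J$ whose coefficients have absolute values with sum $\exp(O(n))$.
By polarization, each monomial is a combination of $4^p$ forms $\prod_{i=1}^p\sqrt{-1}\,\sigma_i\wedge\bar\sigma_i$,
with $|\sigma_i|\le2$ and coefficients of modulus $4^{-p}$.
Subtracting one of these forms from $4^p\Omega_p$ leaves a strongly positive form, as one sees in a coframe adapted to the span of the~$\sigma_i$.
Hence there is a constant $c$ for which the closed forms $c^n\Omega_p\pm{\rm Re}\,\gamma$ and $c^n\Omega_p\pm{\rm Im}\,\gamma$ are strongly positive.

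On a model of $W$ the nef classes $\xi$ and $\tilde\psi_a$ are limits of K\"ahler classes.
By Lemma~\ref{positive}(ii), the absolute value of each term of~\eqref{virt} is at most the corresponding integral with $\gamma$ replaced by $2c^n\Omega_p$.
Finally, $[\Omega_p]$ is a combination of at most $(\dim X+1)^n$ monomials in the~$h_a$, with coefficients in $[0,1]$, and ${\rm rk}\,E=O(D)$.
\end{proof}

We now construct a chart for~$M$ with $O(D)$ coordinates, starting with the data that depend only on~$X$.
Let $\hat X\subset\CC^{N+1}\otimes\CC^2$ be the set of nonzero tensors $x\otimes a$ with $[x]\in X$.
It is the complement of the zero section in $\cO_X(-1)^{\oplus2}$, and we denote its projection to $X$ by~$\varpi$.
Choose a tuple $\Phi$ of homogeneous polynomials of a common degree $e\ge2$ that cut out $\hat X$ as a scheme away from the origin.
For a tensor $u$, let $u'\in\CC^{N+1}$ be its first column. Let $\Xi$ be the set of triples $(u,\rho,\e)$ with
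\beq\label{Xi}
u\in\hat X,\quad u'\ne0,\quad\rho\in T_u\hat X,\quad\e\in\CC^r,\quad d\varpi_u(\rho)=\sum_{i=1}^r\e^i\,\theta_i(u'^{\otimes l}).
\eeq
It is closed in $\{u'\ne0\}$. Fix polynomial equations for it, and a bound $\delta\ge e$ for their degrees.

Choose the linear coordinates $x_0,\dots,x_N$ of $\PP^N$ generally. Then, at the generic point of every~$W$, each $x_i\circ f$ has $d$ simple zeros.
These zeros avoid the nodes, the marked points and the zeros of the other coordinates. This choice does not affect $l,r,e,\delta$.

Introduce $m=\mu-n=O(D)$ further marked points, indexed by
\[
\{n+1,\dots,\mu\}=P\sqcup Q\sqcup R\sqcup Z_0\sqcup\dots\sqcup Z_N,
\]
where $|P|=3D$, $|Q|=2D$, $|R|=5eD$ and $|Z_i|=d$. The same letters denote the corresponding divisors on a curve.
Let $\mathbb L_j$ be the cotangent lines on $\Mb_{g,\mu}$, and let $\bar\psi_j$ be their classes, which are nef. In~\eqref{defdeg} we take
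\[
S=\PP(\cO\oplus\mathbb L_1\oplus\dots\oplus\mathbb L_\mu),\qquad \Psi=\prod_{a=1}^n\bar\psi_a^{\kappa_a},\qquad\kappa_a=\max(k_a-\dim X,0),
\]
and we let $A$ be the divisor at infinity. It is nef, and $\bar\psi_j\le A$.
Its complement parametrizes stable curves $(\Sigma,p_1,\dots,p_\mu)$ with tangent vectors $\lambda_j\in T_{p_j}\Sigma$.
Let $S^\circ$ be the open set where all $\lambda_j\ne0$ and every component $\Gamma$ satisfies
\beq\label{manyR}
|R\cap\Gamma|>\max\{0,\ e\deg\omega(P)|_\Gamma,\ \deg\omega(P+Q)|_\Gamma\}.
\eeq
The tangent vectors kill all automorphisms, so $S^\circ$ is a variety.

Let $Y$ be the vector bundle over $S^\circ$ of triples
\[
s\in H^0(\omega(P))\otimes\CC^{2N+2},\qquad w\in H^0(\omega(P+Q))\otimes\CC^{2N+2},\qquad\e=(\e_j)_{j\in Q}\in(\CC^r)^Q .
\]
As coordinates on $Y$ we use the entries of the $\e_j$ and of the vectors
\beq
u_j=\begin{cases}{\rm Res}_{p_j}s,&j\in P,\\ s(\lambda_j),&j\notin P,\end{cases}
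\qquad
w_j=\begin{cases}{\rm Res}_{p_j}w,&j\in Q,\\ w(\lambda_j),&j\in R.\end{cases}
\eeq
By~\eqref{manyR} they embed $Y$ in $S^\circ\times\Af^K$, where $K$ and $\nu=\dim Y$ are $O(D)$.
The bundles $\pi_*\omega(P)$ and $\pi_*\omega(P+Q)$ on $S$ are nef, being extensions of trivial bundles by the nef Hodge bundle.
Each coordinate extends to a map to $\cO(A)$. So Lemma~\ref{bezout}(i) and Lemma~\ref{maps} give
\beq\label{degY}
\deg Y\lesssim\int_{\Mb_{g,\mu}}\frac{\Psi}{\prod_j(1-\bar\psi_j)}\lesssim\frac{(2g)!\,\mu!}{\prod_a\kappa_a!}.
\eeq

Consider the subscheme of $Y$ defined by
\beq\label{chart}
\Phi(u_j)=0,\qquad j\in R.
\eeq
By~\eqref{manyR} the bundle $\omega(P)^e(-R)$ has no sections on any fibre. Hence \eqref{chart} is equivalent, over any base scheme, to $\Phi(s)=0$.
If moreover $s$ has no zeros, it amounts to a map $f:\Sigma\to X$ together with two sections of
\[
\cA=\omega(P)\otimes L^{-1}
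\]
without common zeros. Let $M^\sharp$ be the open part of the scheme~\eqref{chart} on which $s$ has no zeros, all $u_j'\ne0$,
the map $(\Sigma,p_1,\dots,p_n,f)$ is stable of degree~$d$, and
\beq\label{vanish}
H^1(\cA)=0,\qquad H^1(f^*T_X(Q))=0 .
\eeq
The morphism $M^\sharp\to M$ is smooth, since it amounts to choosing smooth points of the curve and then vectors in vector bundles.
Also $Y$ is smooth over $\mathfrak M_{g,n}$.

Let $\cC^\sharp$ be the normal cone of $M^\sharp$ in~$Y$. Its points are pairs $(y,v)$, where $y\in M^\sharp$ and
the coordinates $v=(v_j)_{j\in R}$ correspond to the equations~\eqref{chart}.
By the construction of the intrinsic normal cone and its compatibility with smooth morphisms \cite[\S3, \S7]{BF97}, there is a smooth surjection
\beq\label{smoothmap}
\cC^\sharp\to\fc\times_MM^\sharp .
\eeq
It assigns to $(y,v)$ a class $\ob(y,v)\in H^1(f^*T_X)$. Neither the fibre of $\cC^\sharp$ over $y$ nor this class depends on the entries $w,\e$ of~$y$.

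On the other hand, the principal parts $\e_j\,\lambda_j\otimes u_j'^{\otimes l}$, $j\in Q$, define a point $\zeta(y)$ of~$E$. As a linear form on $B^{\oplus r}$ it is
\beq\label{zeta}
\zeta(y):(\sigma_1,\dots,\sigma_r)\mapsto\sum_{j\in Q}\sum_{i=1}^r\e_j^i\,\bigl\langle\sigma_i(p_j),\lambda_j\otimes u_j'^{\otimes l}\bigr\rangle .
\eeq
The role of $w$ is to relate $\zeta$ and $\ob$ by equations of bounded degree.
The components of $\fc$ are invariant under scaling, so we are free to choose the sign of~$\ob$.

\begin{lemma}\label{obstruction}
Let $(y,v)\in\cC^\sharp$. The image of $\zeta(y)$ in $H^1(f^*T_X)$ equals $\ob(y,v)$ if and only if the entry $w$ of $y$ can be chosen so that
\beq\label{link}
v_j=d\Phi_{u_j}(w_j)\quad(j\in R),\qquad(u_j,w_j,\e_j)\in\Xi\quad(j\in Q).
\eeq
\end{lemma}
\begin{proof}
Put $\cV=\omega(P)\otimes\CC^{2N+2}$, and let $\cT\subset\cV$ be the kernel of $d\Phi_s$.
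It is the tangent bundle of the twisted cone $\hat X$ along~$s$, so there is an exact sequence
\beq\label{tangent}
0\to\cA^{\oplus2}\to\cT\to f^*T_X\to0 .
\eeq
We first show that there is $\bar w\in H^0(\cV/\cT)$ such that $d\Phi_s(\bar w)$ has the values $v_j$ along~$R$,
and such that its coboundary maps to $\pm\ob(y,v)$, with a universal sign. For $v=0$ take $\bar w=0$.

Otherwise, let $\mathfrak m$ be the maximal ideal of $\cO_{Y,y}$ and let $I$ be the ideal of~$M^\sharp$.
Then $v$ is a nonzero linear form on $I/\mathfrak mI$. Divide $\cO_{Y,y}$ by the kernel of $v$ in $I$ and by a high power of~$\mathfrak m$.
By the Artin--Rees lemma we obtain an Artin ring in which $I$ spans a line $\CC\eta$, with $\mathfrak m\eta=0$ and $\Phi(u_j)=\eta v_j$.
Over this ring we have a curve and a section~$\tilde s$, which defines a map to $X$ modulo~$\eta$.
The class $\ob(y,v)$ is the obstruction to extending this map over the whole ring \cite[\S4, \S6]{BF97}.

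Since $\hat X$ is smooth, on small open sets $U\subset\Sigma$ there are sections $\tilde s-\eta w_U$ annihilated by~$\Phi$.
They give local extensions of the map, and the obstruction is the image of the cocycle $w_U-w_{U'}$, which takes values in~$\cT$.
The $w_U$ glue to a section $\bar w$ of $\cV/\cT$, and $\Phi(\tilde s)=\eta\,d\Phi_s(\bar w)$. This is the required section.

Now let $w$ be a section of $\cV(Q)$. Its principal part at~$p_j$, $j\in Q$, lies in $\cT$ exactly when $w_j\in T_{u_j}\hat X$.
In that case the image of this principal part in $f^*T_X$ is $\lambda_j\otimes d\varpi_{u_j}(w_j)$.

Suppose that \eqref{link} holds. Then $w$ maps to a regular section of $\cV/\cT$, and this section equals $\bar w$ by~\eqref{manyR}.
So the principal parts of $w$ represent the coboundary of~$\bar w$, up to a universal sign. By~\eqref{Xi} their image is that of~$\zeta(y)$.
This proves one implication and fixes the sign of~$\ob$.

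Conversely, $H^1(\cT(Q))=0$ by \eqref{vanish} and~\eqref{tangent}, so $\bar w$ lifts to some $w\in H^0(\cV(Q))$.
If $\zeta(y)$ maps to $\ob(y,v)$, then the principal parts prescribed by $\e$ differ from those given by $w$ by the principal parts of a section of $f^*T_X(Q)$.
This section lifts to $\cT(Q)$ because $H^1(\cA(Q))=0$. Adding the lift to $w$ gives~\eqref{link}.
\end{proof}

For each component $W$ of~$\cC$, choose a dense open part on which the topological type of $\Sigma$ is constant and the zeros of the $x_i\circ f$ are as described above.
Let $W^+$ parametrize the points of this open part, together with further marked points $p_{n+1},\dots,p_\mu$
and nonzero tangent vectors $\lambda_1,\dots,\lambda_\mu$, subject to the following conditions:
\begin{itemize}
\item the $\mu$ marked points are distinct smooth points of~$\Sigma$;
\item $Z_i$ is the zero set of $x_i\circ f$;
\item each component $\Gamma$ carries $3D_\Gamma$ points of~$P$, $2D_\Gamma$ points of $Q$ and $5eD_\Gamma$ points of~$R$.
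\end{itemize}
The morphism $W^+\to W$ is smooth and representable.

\begin{lemma}\label{cover}
For every $W$ and every irreducible component $W'$ of $W^+$ there is an irreducible subvariety $G_{W'}\subset\cC^\sharp$
which dominates $W'$ under the map $(y,v)\mapsto(\zeta(y),(p_j),(\lambda_j))$. These subvarieties can be chosen so that
\beq\label{sumG}
\sum_Wm_W\sum_{W'}\deg G_{W'}\le\delta^{2\nu}\deg Y .
\eeq
\end{lemma}
\begin{proof}
Since \eqref{smoothmap} is smooth, the preimage $\cC^\sharp_W$ of $\fc_W$ is a union of components of $\cC^\sharp$ of multiplicity~$m_W$,
and different $W$ give different components. Let $G_W\subset\cC^\sharp_W$ be the closed subset defined by~\eqref{link}
and by the equations $x_i(u_j')=0$ for $j\in Z_i$, $0\le i\le N$.
By Lemma~\ref{obstruction} we have $\zeta(y)\in W$ on~$G_W$. So $G_W$ maps to the stack of all tuples $(\zeta,(p_j),(\lambda_j))$
with $\zeta\in W$ and $x_i(f(p_j))=0$ for $j\in Z_i$. This stack contains $W^+$ as an open substack.

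We claim that the image of $G_W$ contains~$W^+$. Take a point $(\zeta,(p_j),(\lambda_j))$ of~$W^+$.
By~\eqref{DG} it satisfies~\eqref{manyR}, and $\deg\cA|_\Gamma\ge\deg\omega|_\Gamma+2$ for every~$\Gamma$.
By Serre duality, $\cA$ is globally generated and $H^1(\cA)=0$.
Two general sections of $\cA$ give an $s$ without zeros and with all $u_j'\ne0$.
Since $|Q\cap\Gamma|>D_\Gamma$, we have
\beq\label{noQ}
H^0(\Lambda(-Q))=0 .
\eeq
By duality $H^1(L^{-l}(Q-\sum_{a\le n}p_a))=0$, which gives the second condition in~\eqref{vanish}.
By \eqref{noQ} and~\eqref{zeta} we can choose $\e$ so that $\zeta(y)=\zeta$.
Since \eqref{smoothmap} is surjective, there is $v$ with $(y,v)\in\cC^\sharp_W$ such that $\ob(y,v)$ is the image of~$\zeta$.
Lemma~\ref{obstruction} then provides~$w$. The claim follows.

Hence for each $W'$ there are a component $\cC'$ of $\cC^\sharp_W$ and an irreducible component $G_{W'}$ of $G_W\cap\cC'$ that dominates~$W'$.
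The pair $(\cC',G_{W'})$ determines $(W,W')$. All the equations involved have degree at most~$\delta$, and $\dim\cC'=\nu$.
Applying Lemma~\ref{bezout}(ii) to each~$\cC'$, and Lemma~\ref{bezout}(iii) to~\eqref{chart}, we obtain~\eqref{sumG}.
\end{proof}

It remains to compare the classes coming from $M$ with $A$ and~$H$. The points of $Z_0,\dots,Z_N$ were introduced for this purpose.
For $j\in P\cup Q\cup R$ put $\ell_j=c_1(\Lambda|_{p_j})$. This is a nef class, pulled back from the universal curve over~$M$.

\begin{lemma}\label{classes}
On a model of $G_{W'}$ we have, for $1\le a\le n$ and $j\in P\cup Q\cup R$,
\[
h_a\le H,\qquad\tilde\psi_a\le\bar\psi_a+lh_a,\qquad\ell_j\le A+lH,\qquad\xi\le A+(l+1)H .
\]
\end{lemma}
\begin{proof}
Take a model that also maps to the stack of stable maps with all $\mu$ marked points. Fix an index $j\notin\bigcup Z_i$.
We claim that, at every point of the model, the component carrying $p_j$ survives when the map is forgotten and the $\mu$-pointed curve is stabilized.

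If not, $p_j$ lies on a connected subcurve $T$ of genus zero which meets the rest of the curve in one node and has no other marked point.
By stability, $\deg L|_T>0$. Approach the given point along a general disc in the model.
Every component of a nearby curve carries several marked points, so all the nodes on $T$ are smoothed.
Thus the total space is a normal surface near~$T$, and the intersection form on the components of $T$ is negative definite.

Choose $i$ such that $x_i\circ f$ does not vanish at the attaching node. The horizontal zeros of $x_i\circ f$ are the sections in~$Z_i$, and these miss~$T$.
So near $T$ the divisor of $x_i\circ f$ is an effective divisor $V$ supported on~$T$.
It satisfies $V\cdot\Gamma=\deg L|_\Gamma\ge0$ for all $\Gamma\subset T$. Hence $V^2\ge0$, so $V=0$ and $\deg L|_T=0$. This contradiction proves the claim.

By the claim, the $j$th cotangent line of the $\mu$-pointed stable map is~$\mathbb L_j$.
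Forgetting marked points induces regular maps of cotangent lines. We therefore get regular, generically invertible maps
to $\mathbb L_a$ from the $a$th cotangent line of~$M$, and
\beq\label{regular}
\Lambda|_{p_j}\to\mathbb L_j\otimes L^l|_{p_j},\qquad j\in P\cup Q\cup R .
\eeq
For every index~$j$, pairing with $\lambda_j$ maps $\mathbb L_j$ to $\cO(A)$.
Pairing with $u_j'$ maps $L|_{p_j}$ to $\cO(H)$, because it sends the generators $x_i$ to coordinate functions.
This proves the first three inequalities.

The line bundle $\cO(\xi)$ is the sheaf of rational functions generated by $1$ and by the values of~\eqref{zeta} on regular sections of $B^{\oplus r}$.
Each $\e_j^i$ has poles bounded by~$H$. By \eqref{regular} and the two pairings above, all these values have poles bounded by $A+(l+1)H$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm1}
The $(2g)!$ bound~\eqref{main} holds for every smooth complex projective variety~$X$.
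\end{theorem}
\begin{proof}
Assume first that $n\ge1$. Let $\alpha$ be an admissible class of degree $\dim W$.
On a general fibre of $W^+\to W$, the class $A^\mu\prod_{j\in P\cup Q\cup R}\ell_j$ has degree
\beq\label{fibre}
(d!)^{N+1}\prod_{c\in\{3,2,5e\}}\biggl((cD)!\prod_\Gamma\frac{D_\Gamma^{\,cD_\Gamma}}{(cD_\Gamma)!}\biggr).
\eeq
Indeed, $A^\mu$ has degree one on the space of tangent vectors, and each $Z_i$ has $d!$ orderings.
The multinomial coefficients count the distributions of the other points among the components, and a point moving on $\Gamma$ contributes~$D_\Gamma$.
Since $(cD_\Gamma)!\le(cD_\Gamma)^{cD_\Gamma}$, the number~\eqref{fibre} is at least
\[
(d!)^{N+1}\prod_c(cD)!\,c^{-cD}\gtrsim m! .
\]

The general fibre of $G_{W'}\to W'$ is a subvariety of an affine space. If $\phi$ is its dimension, then $H^\phi$ has degree at least one on it.
As $\int_W\alpha\ge0$, the projection formula gives
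\beq\label{lower}
m!\int_W\alpha\lesssim\sum_{W'}\int_{G_{W'}}\alpha\,A^\mu H^\phi\prod_{j\in P\cup Q\cup R}\ell_j .
\eeq

We estimate each integral on the right. By~\eqref{noQ}, the evaluation map $B^{\oplus r}\to\bigoplus_{j\in Q}(\Lambda|_{p_j})^{\oplus r}$ is generically injective.
Lemma~\ref{graph} lets us replace $c_i(B^{\oplus r})$ by a sum of at most $2^{r|Q|}$ monomials in the~$\ell_j$.
Only nef divisor classes remain, so \eqref{compare} and Lemma~\ref{classes} apply.
Replace $\tilde\psi_a^{k_a}$ by $(\bar\psi_a+lh_a)^{k_a}$. Since $h_a^{\dim X+1}=0$, this is a combination of monomials divisible by $\bar\psi_a^{\kappa_a}$,
with nonnegative coefficients of sum at most $(l+1)^{k_a}$.
Keep the factor~$\Psi$, and replace every other divisor class by $(l+1)(A+H)$.
As $\dim G_{W'}\le\nu=O(D)$, the integral is $\lesssim\deg G_{W'}$.

Combining this with \eqref{lower}, \eqref{sumG} and~\eqref{degY}, we obtain
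\[
\sum_Wm_W\int_W\alpha\lesssim\frac{\deg Y}{m!}\lesssim\frac{(2g)!\,\mu!}{m!\prod_a\kappa_a!}\lesssim\frac{(2g)!\,n!}{\prod_ak_a!}.
\]
The last step uses $\mu!\le2^\mu m!\,n!$ and the inequality
\beq\label{shift}
k!/(k-j)!\le2^{k\dim X},\qquad0\le j\le\min(k,\dim X).
\eeq
By Lemma~\ref{signs}, this proves~\eqref{main} with $\tilde\psi_a$ in place of~$\psi_a$.
To return to~$\psi_a$, write
\[
\psi_a^k\,\ev_a^*\gamma=\sum_{j\le\dim X}\binom kj\,\tilde\psi_a^{k-j}\,\ev_a^*\bigl((-lh)^j\gamma\bigr).
\]
By~\eqref{shift}, this costs another factor $\exp(O(D))$.

Finally, the case $n=0$ follows from the case $n=1$, by the divisor equation if $d>0$ and by the dilaton equation if $d=0$ and $g\ge2$.
\end{proof}

For ${\bf t}=\sum_k\tau_k(t_k)$ with $t_k\in H^{\rm even}(X,\CC)$, the genus $g$ free energy of $X$ is
\[
\F_g({\bf t},q)=\sum_{n,\beta}\frac{q^{h\cdot\beta}}{n!}\langle{\bf t}^n\rangle_{g,\beta}.
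\]
From now on $C\ge1$ is the constant in~\eqref{main}.

\begin{corollary}\label{cor1}
If $\sum_k\|t_k\|/k!\le1/(2C)$ and $|q|\le1/(2C)$, then every $\F_g({\bf t},q)$ converges absolutely, and $|\F_g({\bf t},q)|\le4C^g(2g)!$.
In particular, the Borel transform $\sum_{g\ge2}\F_g\,z^{2g-2}/(2g-2)!$ converges for $|z|^2<1/C$.
\end{corollary}
\begin{proof}
Insert~\eqref{main} and sum the geometric series in $n$ and~$d$.
\end{proof}

Now let $X$ be a Calabi--Yau threefold. Let $\mathcal D$ be the set of $t\in H^2(X,\CC)$ with ${\rm Re}\,t\cdot\beta\ge\log(2C)\,h\cdot\beta$ for all effective~$\beta$.
For $g\ge2$ put $F_g(t)=\sum_\beta\langle\,\rangle_{g,\beta}\exp(-t\cdot\beta)$.

\begin{corollary}\label{cor2}
On $\mathcal D$ we have $|F_g(t)|\le2C^g(2g)!$. If $\chi(X)\ne0$, then for almost every $t\in\mathcal D$,
\[
0<\limsup_{g\to\infty}\biggl(\frac{|F_g(t)|}{(2g)!}\biggr)^{1/g}<\infty .
\]
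\end{corollary}
\begin{proof}
The upper bound follows from~\eqref{main} as before. By~\cite{FP00} the constant maps contribute
\[
|\langle\,\rangle_{g,0}|=\frac{|\chi(X)|}2\,\frac{|B_{2g}B_{2g-2}|}{2g\,(2g-2)\,(2g-2)!}\ge c^g(2g)!
\]
for some $c>0$, where the $B_{2g}$ are Bernoulli numbers.

Fix $t\in\mathcal D$. The function $q\mapsto F_g(t-h\log q)$ is holomorphic for $|q|<2$, with value $\langle\,\rangle_{g,0}$ at $q=0$.
The functions $g^{-1}\log\bigl(|F_g(t-h\log q)|/(2g)!\bigr)$ are uniformly bounded above on the circle $|q|=1$.
By Jensen's inequality their means over this circle are at least $\log c$.
By Fatou's lemma their upper limit is finite almost everywhere on the circle. Fubini's theorem completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Agg21} A. Aggarwal, Large genus asymptotics for intersection numbers and principal strata volumes of quadratic differentials. Invent. Math. {\bf 226} (2021), 897--1010.

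\bibitem{Beh97} K. Behrend, Gromov--Witten invariants in algebraic geometry. Invent. Math. {\bf 127} (1997), 601--617.

\bibitem{BF97} K. Behrend, B. Fantechi, The intrinsic normal cone. Invent. Math. {\bf 128} (1997), 45--88.

\bibitem{Ber09} B. Berndtsson, Curvature of vector bundles associated to holomorphic fibrations. Ann. of Math. {\bf 169} (2009), 531--560.

\bibitem{BEG24} G. Borot, B. Eynard, A. Giacchetto, The factorial growth of topological recursion. arXiv:2409.17838.

\bibitem{CI15} T. Coates, H. Iritani, On the convergence of Gromov--Witten potentials and Givental's formula. Michigan Math. J. {\bf 64} (2015), 587--631.

\bibitem{CSV16} R. Couso-Santamar\'ia, R. Schiappa, R. Vaz, On asymptotics and resurgent structures of enumerative Gromov--Witten invariants. arXiv:1605.07473.

\bibitem{Dem} J.-P. Demailly, Complex Analytic and Differential Geometry. Institut Fourier, 2012.

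\bibitem{Div16} S. Diverio, Segre forms and Kobayashi--L\"ubke inequality. Math. Z. {\bf 283} (2016), 1033--1047.

\bibitem{FP00} C. Faber, R. Pandharipande, Hodge integrals and Gromov--Witten theory. Invent. Math. {\bf 139} (2000), 173--199.

\bibitem{Fin22} S. Finski, On characteristic forms of positive vector bundles, mixed discriminants, and pushforward identities. J. London Math. Soc. {\bf 106} (2022), 1539--1579.

\bibitem{Ful98} W. Fulton, Intersection Theory, 2nd edition. Springer, 1998.

\bibitem{FL83} W. Fulton, R. Lazarsfeld, Positive polynomials for ample vector bundles. Ann. of Math. {\bf 118} (1983), 35--60.

\bibitem{FuP97} W. Fulton, R. Pandharipande, Notes on stable maps and quantum cohomology. Proc. Sympos. Pure Math. {\bf 62}, Part~2 (1997), 45--96.

\bibitem{GP88} D. Gross, V. Periwal, String perturbation theory diverges. Phys. Rev. Lett. {\bf 60} (1988), 2105--2108.

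\bibitem{GKKM23} J. Gu, A.-K. Kashani-Poor, A. Klemm, M. Mari\~no, Non-perturbative topological string theory on compact Calabi--Yau 3-folds. arXiv:2305.19916.

\bibitem{GYZ26} J. Guo, D. Yang, D. Zagier, On uniform large genus asymptotics of Witten's intersection numbers. arXiv:2603.15233.

\bibitem{GTX26} S. Guo, G. Tian, T. Xu, All-genus large-degree asymptotics for Gromov--Witten invariants of the projective plane. arXiv:2608.18883.

\bibitem{Iri26} H. Iritani, Convergence of Gromov--Witten potentials by localization. arXiv:2611.41362.

\bibitem{Ko92} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function. Comm. Math. Phys. {\bf 147} (1992), 1--23.

\bibitem{KM94} M. Kontsevich, Yu. Manin, Gromov--Witten classes, quantum cohomology, and enumerative geometry. Comm. Math. Phys. {\bf 164} (1994), 525--562.

\bibitem{Laz04} R. Lazarsfeld, Positivity in Algebraic Geometry II. Springer, 2004.

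\bibitem{LLYZ26} C. Li, Z. Liu, T. Y. Yu, C. Zhang, Convergence and semisimplicity of big quantum cohomology of flag varieties. arXiv:2610.28418.

\bibitem{McL26} M. McLean, Bounds for genus zero Gromov--Witten invariants. arXiv:2606.16997.

\bibitem{Mil26} T. Milanov, Convergence of the big J-function of a GKM manifold. arXiv:2611.23650.

\bibitem{O00} A. Okounkov, Random matrices and random permutations. Int. Math. Res. Not. 2000, no.~20, 1043--1095.

\bibitem{She91} S. Shenker, The strength of nonperturbative effects in string theory. In: Random Surfaces and Quantum Gravity (Carg\`ese, 1990), Plenum, 1991, 191--200.

\bibitem{Wi91} E. Witten, Two-dimensional gravity and intersection theory on moduli space. Surveys in Differential Geometry {\bf 1} (1991), 243--310.

\bibitem{Y26} D. Yang, KdV integrability in GUE correlators. arXiv:2603.24956.

\bibitem{Zin14} A. Zinger, The genus 0 Gromov--Witten invariants of projective complete intersections. Geom. Topol. {\bf 18} (2014), 1035--1114.

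\bibitem{Zin16} A. Zinger, Some conjectures on the asymptotic behavior of Gromov--Witten invariants. arXiv:1610.02971.

\end{thebibliography}

\end{document}
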